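\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problemA}{Problem A}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Non-density of irreducible operators]{Irreducible operators are not dense in the trace-class norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fang, Jiang, Ma, Shen, Shi and Wang proved that the density of irreducible operators in the trace-class norm is equivalent to each of two statements about generators of type $\mathrm{II}_1$ factors. They left open whether these statements are true.

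We give a short proof of their theorem by showing that one operator, Voiculescu's circular operator, refutes all three statements. This also settles the density problem in the negative. The proof rests on two lemmas. One solves a linear system with more unknowns than equations, and the other computes the trace of a commutator.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cH$ be a complex Hilbert space of countably infinite dimension, and let $\cB(\cH)$ be the algebra of bounded operators on it. We write $W^*(T)$ for the von Neumann algebra generated by $T\in\cB(\cH)$, $\Tr$ for the usual trace, and $\|\cdot\|_1$ for the trace-class norm. An operator is \emph{irreducible} if $0$ and $I$ are the only orthogonal projections commuting with it. This paper concerns the following question, stated under the same name in \cite{FJMSSW}.

\begin{problemA}
Can every $T\in\cB(\cH)$ be made irreducible by adding an operator of arbitrarily small trace-class norm?
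\end{problemA}

\subsection{The density problem for irreducible operators}

For the operator norm, the analogous question was answered affirmatively by Halmos \cite{Hal}, and a short proof was found by Radjavi and Rosenthal \cite{RR}. Herrero \cite[Lemma 4.33]{Her} obtained the same answer for the Schatten $p$-norm, $p>1$. His argument starts by diagonalizing the real part of $T$ with the Weyl--von Neumann--Kuroda theorem \cite{Kur}.

\subsection{Trace-class perturbations}

For $p=1$ that first step is unavailable. By the theorem of Kato \cite{Kato} and Rosenblum \cite{Ros}, no self-adjoint trace-class perturbation removes the absolutely continuous part of a self-adjoint operator.

Fang, Jiang, Ma, Shen, Shi and Wang \cite{FJMSSW} nevertheless constructed the required perturbation for many operators. These include every $T$ for which $W^*(T)$ is of finite type I, or is of type $\mathrm{II}_1$ and not a factor. For type $\mathrm{II}_1$ factors they proposed the following.

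\begin{conjecture}[\cite{FJMSSW}]\label{conj}
If $T\in\cB(\cH)$ generates a type $\mathrm{II}_1$ factor and $\varepsilon>0$, then some $K$ with $\|K\|_1<\varepsilon$ makes $T+K$ a finite or countable direct sum of irreducible operators.
\end{conjecture}

We shall see that a pair of free semicircular operators has a stability property of Kato--Rosenblum type, and that this property is incompatible with the conjecture.

\subsection{The main theorem and an outline of its proof}

The following is the main theorem of \cite{FJMSSW}.

\begin{theorem}[Main Theorem]\label{thm main}
These three assertions are equivalent.
\begin{enumerate}
\item Every operator on $\cH$ is a $\|\cdot\|_1$-limit of irreducible operators.
\item Every operator on $\cH$ that generates a type $\mathrm{II}_1$ factor with a cyclic vector is a $\|\cdot\|_1$-limit of irreducible operators.
\item Conjecture \ref{conj} holds.
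\end{enumerate}
\end{theorem}

The proof in \cite{FJMSSW}, the only one we know of, goes through the type decomposition of von Neumann algebras. It needs separate results for the finite type I, the type $\mathrm{II}_1$ and the properly infinite summands, and then a gluing argument. We prove the equivalence by showing that \emph{all three assertions are false}.

Let $C=X_1+iX_2$ be the circular operator on the full Fock space, recalled in Section \ref{sec prelim}. It generates a type $\mathrm{II}_1$ factor with a cyclic vector, so the next result suffices.

\begin{theorem}\label{thm circular}
If $\|K\|_1<1/4$, then $C+K$ is neither irreducible nor a direct sum of irreducible operators.
\end{theorem}

The plan is to find a nonzero operator $W$ that intertwines the real and imaginary parts of $C+K$ with those of $C$.

\smallskip
\noindent\textbf{Step 1.} If $K$ is a finite matrix, an intertwiner is found by solving $m-1$ linear equations in $m$ unknowns over $W^*(C)'$. A trace formula then bounds one of its matrix entries from below, independently of $m$.

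\smallskip
\noindent\textbf{Step 2.} For general $K$, we truncate and take a weak limit. The lower bound keeps the limit nonzero.

\smallskip
\noindent\textbf{Step 3.} If $C+K$ were a direct sum of irreducible operators, $W$ would produce a minimal projection in a type $\mathrm{II}_1$ factor.

\smallskip
We use no result of \cite{FJMSSW} and no scattering theory. Apart from textbook facts on finite von Neumann algebras, we quote only the description of $W^*(C)$ and its commutant given in Section \ref{sec prelim}.

Several ingredients have precedents. The Fock space model is due to Voiculescu \cite{VDN}, as is the use of right annihilation operators as a dual system \cite{Voi98}. Their finite-rank commutators were studied by Miyagawa \cite{Miy}. Producing solutions by counting dimensions over a finite von Neumann algebra is familiar from $L^2$-index theory \cite{Ati}. Our trace formula is in the spirit of Helton and Howe \cite{HH}, and of Connes' expression of the trace on the reduced $C^*$-algebra of a free group as an operator trace \cite[Section IV.5]{Con}. Finally, Austin's Szeg\H{o}-type theorem for free groups \cite{Aus} suggested that a stability result of this kind should hold, although it is not used below.

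Section \ref{sec prelim} fixes the notation and Section \ref{sec perturb} proves the two lemmas. Section \ref{sec proof} proves Theorems \ref{thm circular} and \ref{thm main}. It ends with a supplement that removes the restriction $\|K\|_1<1/4$.

\section{Preliminaries}\label{sec prelim}

\subsection{The circular operator}

We may take $\cH$ to have an orthonormal basis $\{e_u\}$ indexed by the finite words $u$ in the letters $1,2$. Let $|u|$ be the length of $u$, and let $\Omega$ be the basis vector of the empty word. Let $P_n$ be the projection onto $\operatorname{span}\{e_u:|u|<n\}$, so that $P:=P_1$ projects onto $\mathbb C\Omega$. For $j=1,2$ and each word $w$, define
\[
L_je_u=e_{ju},\qquad R_we_u=e_{uw},\qquad X_j=L_j+L_j^*,\qquad C=X_1+iX_2 .
\]
Put $\cM=W^*(C)$. Let $\cN_0$ be the unital algebra generated by $R_1+R_1^*$ and $R_2+R_2^*$, and let $\cN$ be its weak-operator closure. We use the following standard facts; see \cite[Section 2.6]{VDN}.

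\begin{quote}
\emph{The algebras $\cM$ and $\cN$ are type $\mathrm{II}_1$ factors, $\cM'=\cN$, and $\Omega$ is a cyclic and separating trace vector for each of them.}
\end{quote}

We write $\tau(y)=\langle y\Omega,\Omega\rangle$ for the tracial state on $\cN$. Since $e_{uj}=(R_j+R_j^*)e_u-R_j^*e_u$, induction on the length gives
\begin{equation}\label{eq basis}
e_u\in\cN_0\Omega\quad\text{for every word }u .
\end{equation}

We also need two commutation relations, where $[A,B]=AB-BA$. From $L_j^*L_j=I$ and $L_1L_1^*+L_2L_2^*=I-P$ we get
\begin{equation}\label{eq XL}
[X_1,L_1]+[X_2,L_2]=I+P .
\end{equation}
Next, $R_w^*$ commutes with $L_j^*$. If $|u|\geqslant|w|$, then $ju$ ends in $w$ exactly when $u$ does, and so $R_w^*L_je_u=L_jR_w^*e_u$. Therefore
\begin{equation}\label{eq RL}
[R_w^*,X_j]=[R_w^*,L_j]\ \text{ vanishes on }(I-P_n)\cH\ \text{ if }|w|\leqslant n .
\end{equation}
In particular, these commutators have finite rank.

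\subsection{Intertwiners}

Given $K\in\cB(\cH)$, write $K=K_1+iK_2$ with $K_1,K_2$ self-adjoint, and put
\[
Y_j=X_j+K_j,\qquad D_j(V)=X_jV-VY_j\quad\text{for }V\in\cB(\cH).
\]
Note that $D_j(yV)=yD_j(V)$ for $y\in\cN$. We call $W$ an \emph{intertwiner for $K$} if $D_1(W)=D_2(W)=0$. In that case $Y_jW^*=W^*X_j$, so $WW^*\in\cN$ and $W^*W$ commutes with $Y_1$ and $Y_2$.

We shall look for intertwiners in the left $\cN$-module
\[
\cE=\operatorname{span}\{yR_w^*: y\in\cN,\ w\text{ a word}\}.
\]
By \eqref{eq basis}, every operator in $\cE$ maps each $e_u$ into $\cN\Omega$.

\section{Finite-rank perturbations of the circular operator}\label{sec perturb}

The first lemma supplies intertwiners that are almost coisometric.

\begin{lemma}\label{lem existence}
Suppose that $K=P_nKP_n$, and let $\delta>0$. Then there is an intertwiner $W\in\cE$ for $K$ with $\|W\|\leqslant1$ and $\tau(WW^*)>1-\delta$.
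\end{lemma}

\begin{proof}
Let $|w|\leqslant n$. By \eqref{eq RL}, the operator $D_j(R_w^*)=[X_j,R_w^*]-R_w^*K_j$ vanishes on $(I-P_n)\cH$. It maps each $e_u$ to a finite linear combination of basis vectors. So \eqref{eq basis} gives $D_j(R_w^*)e_u=s_{w,(j,u)}\Omega$ for some $s_{w,(j,u)}\in\cN$. Hence $V=\sum_{|w|\leqslant n}y_wR_w^*$, with $y_w\in\cN$, is an intertwiner provided that
\begin{equation}\label{eq system}
\sum_{|w|\leqslant n}y_w\,s_{w,(j,u)}=0\qquad\text{for }j=1,2\text{ and }|u|<n .
\end{equation}
This system has $m=2^{n+1}-1$ unknowns and $2(2^n-1)=m-1$ equations.

Append a zero column to the matrix $(s_{w,(j,u)})$ to obtain $S\in M_m(\cN)$. As $M_m(\cN)$ is a finite von Neumann algebra, $S=U|S|$ for a \emph{unitary} $U\in M_m(\cN)$. The last column of the self-adjoint matrix $|S|=U^*S$ is zero, and hence so is its last row. Thus the last row $(y_w)$ of $U^*$ solves \eqref{eq system}, and $\sum_wy_wy_w^*=I$.

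Let $V$ be the corresponding intertwiner, and let $q\in\cN$ be the kernel projection of $h=VV^*\in\cN$. Then $qV=0$, so for $|u|\leqslant n$ we have
\[
0=qVe_u=qy_u\Omega+\sum_{|w|<|u|}qy_wR_w^*e_u .
\]
Since $\Omega$ is separating, induction on $|u|$ gives $qy_u=0$ for all these $u$. Hence $q=\sum_wqy_wy_w^*=0$.

For $t>0$, the intertwiner $W=(h+tI)^{-1/2}V\in\cE$ satisfies $WW^*=h(h+tI)^{-1}$. As $h$ is injective, this increases strongly to $I$ when $t\downarrow0$. Any sufficiently small $t$ will do.
\end{proof}

The second lemma relates $WW^*$ to the action of $W$ on finitely many vectors. For a trace-class operator $K$, put
\[
\rho_K=P+[K_1,L_1]+[K_2,L_2],\qquad\text{so that}\quad\|\rho_K-P\|_1\leqslant4\|K\|_1 .
\]

\begin{lemma}\label{lem trace}
If $K$ has finite rank and $W\in\cE$ is an intertwiner for $K$, then
\[
\tau(yWW^*)=\Tr(yW\rho_KW^*)\qquad\text{for all }y\in\cN .
\]
\end{lemma}

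\begin{proof}
Expanding both sides shows that, for every $V\in\cB(\cH)$,
\[
D_j([V,L_j])=[D_j(V),L_j]+V[Y_j,L_j]-[X_j,L_j]V .
\]
Summing over $j$ and using \eqref{eq XL}, we obtain
\begin{equation}\label{eq F}
F(V):=\sum_{j=1}^2D_j([V,L_j])=\sum_{j=1}^2[D_j(V),L_j]+V\rho_K-PV .
\end{equation}
We claim that $F(V)$ has finite rank and $\Tr(F(V)W^*)=0$ for all $V\in\cE$.

By linearity we may assume that $V=zR_w^*$ with $z\in\cN$. Then $D_j(V)=zD_j(R_w^*)$, and $D_j(R_w^*)$ has finite rank by \eqref{eq RL}. So the right side of \eqref{eq F} is a finite sum of terms $AzB$, where $A$ and $B$ do not depend on $z$ and one of them has finite rank. It follows that $\Tr(F(V)W^*)$ is weak-operator continuous in $z$, and we may assume that $z\in\cN_0$.

Now $V$ is a polynomial in $R_1,R_2,R_1^*,R_2^*$. Each of these commutes with $L_j$ modulo finite rank, so $G_j=[V,L_j]$ has finite rank. Since $Y_jW^*=W^*X_j$,
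\[
\Tr\big(D_j(G_j)W^*\big)=\Tr(X_jG_jW^*-G_jW^*X_j)=0 .
\]
This proves the claim.

Finally, take $V=yW$. Then $D_j(V)=0$, and the claim reads
\[
\Tr(yW\rho_KW^*)=\Tr(PyWW^*)=\tau(yWW^*).\qedhere
\]
\end{proof}

\begin{example}
For $K=tP$ with $t$ real, $W=I-tR_1^*$ is an intertwiner and $\rho_K=(I-tL_1)P$. Both sides of the formula in Lemma \ref{lem trace} equal $(1+t^2)\tau(y)-t\langle ye_1,\Omega\rangle$.
\end{example}

\section{Proof of the Main Theorem}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{thm circular}]
Let $\|K\|_1<1/4$.

\smallskip
\noindent\textbf{Step 1.}
For each $n$, Lemma \ref{lem existence} gives an intertwiner $W_n\in\cE$ for $P_nKP_n$ such that
\begin{equation}\label{eq Wn}
\|W_n\|\leqslant1\qquad\text{and}\qquad\tau(I-W_nW_n^*)<1/n .
\end{equation}
Write $W_n\Omega=a\Omega$ with $a\in\cN$. After multiplying $W_n$ on the left by a unitary in $\cN$, we may assume that $a\geqslant0$. Put $y=(I+a)^{-1}$ and $\rho_n=\rho_{P_nKP_n}$. Then $0\leqslant y\leqslant I$ and
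\[
\Tr(yW_nPW_n^*)=\langle ya\Omega,a\Omega\rangle=\tau(ya^2).
\]
Hence, by Lemma \ref{lem trace},
\begin{align*}
1-\langle W_n\Omega,\Omega\rangle
&=\tau(I-a)=\tau(y)-\tau(ya^2)\\
&=\tau\big(y(I-W_nW_n^*)\big)+\Tr\big(yW_n(\rho_n-P)W_n^*\big)\\
&\leqslant 1/n+4\|K\|_1 .
\end{align*}

\smallskip
\noindent\textbf{Step 2.}
Let $W$ be a weak-operator cluster point of the contractions $W_n$. Since $K_j$ is compact,
\begin{equation}\label{eq almost}
\|X_jW_n-W_n(X_j+K_j)\|\leqslant\|P_nK_jP_n-K_j\|\longrightarrow0 .
\end{equation}
So $W$ is an intertwiner for $K$. It is nonzero, because Step 1 gives $\langle W\Omega,\Omega\rangle\geqslant1-4\|K\|_1>0$.

\smallskip
\noindent\textbf{Step 3.}
Suppose that $C+K$ is a direct sum of one or more irreducible operators. Then $WQ\neq0$ for the projection $Q$ onto one of the summands. The operator $WQ$ is an intertwiner, so irreducibility forces $QW^*WQ$ to be a positive multiple of $Q$. A scalar multiple of $WQ$ is therefore a partial isometry with initial projection $Q$ and final projection $q\in\cN$. It implements a unitary equivalence between $(C+K)|_{Q\cH}$ and $C|_{q\cH}$.

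Thus $C|_{q\cH}$ is irreducible, which makes $q$ a minimal projection of $\cM'=\cN$. A type $\mathrm{II}_1$ factor has no minimal projection, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The operator $C$ generates a type $\mathrm{II}_1$ factor with cyclic vector $\Omega$. By Theorem \ref{thm circular}, each of (1), (2) and (3) fails for $T=C$. The three assertions are all false, and in particular they are equivalent.
\end{proof}

We close with a supplement that is not needed for the Main Theorem. The same two lemmas cover trace-class perturbations of any size.

\begin{proposition}
For every trace-class operator $K$, the operator $C+K$ is neither irreducible nor a direct sum of irreducible operators.
\end{proposition}

\begin{proof}
By Step 3, it suffices to find a nonzero intertwiner for $K$. Suppose there is none. Choose intertwiners $W_n\in\cE$ for $P_nKP_n$ satisfying \eqref{eq Wn}, and let $\rho_n=\rho_{P_nKP_n}$. For each word $u$, write $W_ne_u=a_{n,u}\Omega$ with $a_{n,u}\in\cN$, and let $a_{n,u}=v_{n,u}|a_{n,u}|$ be the polar decomposition. By \eqref{eq almost}, every weak-operator cluster point of $(v_{n,u}^*W_n)_n$ is an intertwiner for $K$, and hence is zero. Therefore
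\[
\tau(|a_{n,u}^*|)=\tau(|a_{n,u}|)=\langle v_{n,u}^*W_ne_u,\Omega\rangle\longrightarrow0\qquad(n\to\infty).
\]

Fix $k$ with $\|(I-P_k)\rho_K\|_1<1/4$, and then $\delta>0$ with $2^k\delta\|\rho_K\|_1<1/4$. Let $q_n\in\cN$ be the infimum, over $|u|<k$, of the spectral projections of $|a_{n,u}^*|$ for $[0,\delta]$. Then
\[
\tau(I-q_n)\leqslant\delta^{-1}\sum_{|u|<k}\tau(|a_{n,u}^*|)\longrightarrow0 .
\]
Moreover $\|q_nW_ne_u\|\leqslant\|q_na_{n,u}\|\leqslant\delta$ for $|u|<k$, so $\|q_nW_nP_k\|\leqslant2^k\delta$. Lemma \ref{lem trace} now gives
\[
\tau(q_nW_nW_n^*)=\Tr(q_nW_n\rho_nW_n^*)\leqslant\|\rho_n-\rho_K\|_1+\tfrac14+\tfrac14 .
\]
The left side tends to $1$ by \eqref{eq Wn}. The right side tends to $1/2$, because $\|P_nKP_n-K\|_1\to0$. This contradiction finishes the proof.
\end{proof}

\end{document}
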